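\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tors}{\operatorname{Tors}}

\begin{document}

\begin{center}
{\LARGE\bf Balanced Calabi-Yau structures\\[2mm] on simply connected 6-manifolds}
\end{center}
\begin{center}
Claude\\
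Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
\begin{center}
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract}. The suspensions of Qin--Wang and Fino--Grantcharov--Verbitsky are balanced non-K\"ahler manifolds with trivial canonical bundle. They lead to the question of which smooth manifolds carry such a structure. We answer it for simply connected 6-manifolds, up to connected sum with copies of $S^3\times S^3$. If $M$ is any closed simply connected spin 6-manifold, then for all sufficiently large $k$ the manifold $M\#k(S^3\times S^3)$ has a complex structure with trivial canonical bundle which admits a balanced metric and satisfies the $\ddb$-lemma. The spin condition is necessary. In particular, the second homology group of such a threefold is arbitrary, and its cubic form and Pontryagin class obey no constraints beyond those of differential topology. We also prove a criterion for the smoothing of a normal crossing threefold to be balanced.
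\end{minipage}
\end{center}
}

\tableofcontents

\section{Introduction}

Compact complex threefolds with trivial canonical bundle and a balanced metric are the spaces on which the Hull-Strominger system is posed (\cite{St}, \cite{Hu}). They also arise from K\"ahler Calabi-Yau threefolds by conifold transitions (\cite{Re}, \cite{FLY}). A basic problem is to understand their topology. Qin and Wang \cite{QW} used the suspension of a hyperbolic automorphism of a Kummer surface to obtain non-K\"ahler threefolds with trivial canonical bundle which share many topological properties with K\"ahler manifolds. Fino, Grantcharov and Verbitsky \cite{FGV} proved that these suspensions are balanced and carry no pluriclosed metric.

A suspension has infinite fundamental group. In the simply connected case several other families are known. The work of Clemens, Friedman, Lu and Tian (\cite{Cl2}, \cite{Fr3}, \cite{LT}) gives complex structures with trivial canonical bundle on $\#k(S^3\times S^3)$ for $k\geq 2$. Friedman \cite{Fr3} used flops to produce infinitely many topological types with $b_2=1$. Fine and Panov \cite{FP} found examples coming from hyperbolic geometry, and Hashimoto and Sano \cite{HS} showed that $b_2$ is unbounded. Each of these constructions realizes a special collection of 6-manifolds. Even without a condition on the canonical bundle, deciding which 6-manifolds are complex is a long-standing problem (see \cite{OV} and \cite[Problem 52]{Ya}).

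In this paper we show that, after stabilization by $S^3\times S^3$, the only obstruction in the simply connected case is the second Stiefel-Whitney class. Our main result (Theorem \ref{main}) is the following.

\begin{quote}
{\em Let $M$ be a closed, oriented, simply connected spin $6$-manifold. For all sufficiently large $k$, the connected sum $M\#k(S^3\times S^3)$ admits a complex structure with trivial canonical bundle which is balanced and satisfies the $\ddb$-lemma.}
\end{quote}

The homology of $M$ may have torsion. Some stabilization is unavoidable, because a holomorphic volume form forces $b_3\geq 2$. We do not determine the smallest possible $k$.

The construction starts from a K3 surface $S$ with two embeddings into $\PP^3$, whose polarizations are far apart in the ample cone. This is the effect that a high power of a hyperbolic automorphism has on a polarization. We blow up curves of $S$ in one copy of $\PP^3$, glue the two copies along $S$, and smooth the union. The idea that a twisted gluing leaves room for arbitrarily many blow-ups is due to Hashimoto and Sano \cite{HS}. We use this room in a new way. We first choose rational curves in $\PP^3$, and only afterwards the centres of the blow-ups, making them pass through the points where the rational curves meet $S$. The result is a threefold containing disjoint $(-1,-1)$-curves in any prescribed list of homology classes. Flopping some of them adjusts the cubic form and the Pontryagin class. Contracting others and smoothing the nodes adjusts the second homology.

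In Sections \ref{sec-top} and \ref{sec-cy} we collect what we need about 6-manifolds, flops and smoothings. In Section \ref{sec-smooth} we prove that balanced metrics and the $\ddb$-lemma pass to the smoothing of certain normal crossing threefolds. The part concerning the $\ddb$-lemma follows \cite{Fr4}, \cite{Li} and \cite{Ch}. The part concerning balanced metrics extends the existence theorem of Fu, Li and Yau \cite{FLY} for conifold transitions, by a different method. In Section \ref{sec-curves} we construct the threefolds with prescribed rational curves, and in Section \ref{sec-main} we prove the main theorem. Section \ref{sec-ex} contains examples and consequences.

\section{Spin 6-manifolds and their surgeries}\label{sec-top}

We recall the classification of 6-manifolds with torsion-free homology, following \cite{Wa} and \cite{Zh}. Then we explain how to reach all other simply connected spin 6-manifolds from these. Homology has integer coefficients unless stated otherwise.

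\subsection{Wall's invariants}

\begin{definition}
By a {\bf spin 6-manifold} we always mean a closed, oriented, simply connected smooth manifold $M$ of dimension 6 with $w_2(M)=0$. Its {\bf Wall invariants} are the forms
\[
\mu(x,y,z)=\int_M x\cup y\cup z,\qquad p(x)=\int_M p_1(M)\cup x
\]
on $H^2(M)$. Diffeomorphisms are assumed to preserve the orientation.
\end{definition}

If $F=H_2(M)$ is free, then all the homology of $M$ is free, by Poincar\'e duality. The number $b_3(M)$ is always even.

\begin{theorem}[Wall \cite{Wa}; see also \cite{Zh}]\label{wall}
Let $F$ be a free abelian group of finite rank.
\begin{description}
\item[(i)] A symmetric trilinear form $\mu$ and a linear form $p$ on $F^*$ are the Wall invariants of a spin 6-manifold with $H_2=F$ if and only if
\begin{equation}\label{cong}
\mu(x,x,y)\equiv\mu(x,y,y)\pmod 2,\qquad p(x)\equiv 4\mu(x,x,x)\pmod{24}
\end{equation}
for all $x,y\in F^*$.
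\item[(ii)] Let $M_1,M_2$ be spin 6-manifolds with free $H_2$ and equal $b_3$. Every isomorphism $H_2(M_1)\to H_2(M_2)$ compatible with the Wall invariants is induced by a diffeomorphism.
\end{description}
\end{theorem}

For $\ell\in F$, denote by $w(\ell)$ the pair of forms
\[
(x,y,z)\mapsto x(\ell)\,y(\ell)\,z(\ell),\qquad x\mapsto 4x(\ell).
\]
It satisfies \eqref{cong}, and $w(-\ell)=-w(\ell)$.

\begin{lemma}\label{gen}
Every pair $(\mu,p)$ satisfying \eqref{cong} can be written as $-w(\ell_1)-\dots-w(\ell_u)$ with $\ell_1,\dots,\ell_u\in F$.
\end{lemma}

\begin{proof}
Since $w(-\ell)=-w(\ell)$, it suffices to reduce $(\mu,p)$ to zero by adding integer multiples of pairs $w(\ell)$. Fix a basis $f_\alpha$ of $F$, and let $\mu_{\alpha\beta\gamma}$, $p_\alpha$ be the coefficients of $\mu$ and $p$.

Using $w(f_\alpha+f_\beta+f_\gamma)$, we remove the coefficients with three distinct indices. For $\ell=f_\alpha+f_\beta$ and $\ell=f_\alpha-f_\beta$, the coefficients $(\mu_{\alpha\alpha\beta},\mu_{\alpha\beta\beta})$ of $w(\ell)$ are $(1,1)$ and $(-1,1)$. These generate all pairs of integers of equal parity, so by \eqref{cong} we can remove the coefficients with two distinct indices. Using $w(f_\alpha)$ we then achieve $\mu=0$. Now every $p_\alpha$ is divisible by 24, and we finish with $8w(f_\alpha)-w(2f_\alpha)=(0,24f_\alpha)$.
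\end{proof}

\subsection{Surgery on 2-spheres}

Let $M$ be a spin 6-manifold and $\gamma_1,\dots,\gamma_s\in H_2(M)=\pi_2(M)$. These classes are represented by disjoint embedded spheres, which are unique up to isotopy by general position. Their normal bundles are trivial because $w_2=0$. The framings are unique because $\pi_2(SO(4))=0$. Hence the result $M(\gamma_1,\dots,\gamma_s)$ of replacing each $S^2\times D^4$ by $D^3\times S^3$ depends only on the classes $\gamma_i$.

\begin{remark}\label{surg}
We shall use the following standard properties of this surgery.
\begin{description}
\item[(i)] $M(\gamma_1,\dots,\gamma_s)$ is a spin 6-manifold with second homology group $H_2(M)/\langle\gamma_1,\dots,\gamma_s\rangle$ and Euler characteristic $\chi(M)-2s$.
\item[(ii)] Its Wall invariants are the restrictions of those of $M$ to the annihilator of the $\gamma_i$. Indeed, a class in this annihilator can be represented by a cocycle supported away from the spheres.
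\item[(iii)] $M(0)$ is diffeomorphic to $M\#(S^3\times S^3)$.
\end{description}
\end{remark}

\begin{lemma}\label{free}
Every spin 6-manifold $M$ is diffeomorphic to $M'(\gamma_1,\dots,\gamma_s)$ for some spin 6-manifold $M'$ with free $H_2(M')$.
\end{lemma}

\begin{proof}
We use induction on the order of $\Tors H_2(M)$. Suppose that this group is non-zero. Since $\Tors H_3(M)\cong\Tors H^3(M)\cong\Tors H_2(M)$, there is a non-zero torsion class $\xi\in H_3(M)$. By the Hurewicz theorem and the Whitney trick, $\xi$ is represented by an embedded 3-sphere. Its normal bundle is trivial because $\pi_2(SO(3))=0$.

Let $U$ be the complement of a tubular neighbourhood of this sphere, and put $M_1=U\cup(D^4\times S^2)$. Then $M_1$ is a spin 6-manifold with $H_2(M_1)=H_2(U)$, and $M$ is obtained from $M_1$ by surgery on a 2-sphere. The map $H_3(M)\to H_3(M,U)=\Z$ is the intersection with $\xi$, which vanishes. So we have an exact sequence
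\[
0\to\Z\to H_2(M_1)\to H_2(M)\to 0.
\]
If it split, the map $H^2(U)\to H^3(M,U)=\Z$ would be onto, and the Poincar\'e dual of $\xi$ would vanish. Thus it does not split. It follows that the injection $\Tors H_2(M_1)\to\Tors H_2(M)$ is not onto, and we apply the induction hypothesis to $M_1$.
\end{proof}

\section{Calabi-Yau threefolds, flops and smoothings}\label{sec-cy}

\subsection{Flops}

\begin{definition}
A {\bf Calabi-Yau threefold} is a compact connected complex threefold with trivial canonical bundle. It is not assumed to be K\"ahler. A Hermitian form $\omega$ on a threefold is {\bf balanced} if $d(\omega^2)=0$, and {\bf pluriclosed} if $dd^c\omega=0$.
\end{definition}

It is convenient to have a name for the properties that we carry through the construction.

\begin{definition}
A compact connected complex threefold is {\bf admissible} if it has a balanced metric, satisfies the $\ddb$-lemma, and has $b_1=h^{2,0}=0$.
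\end{definition}

\begin{remark}\label{blow}
The blow-up of a threefold $X$ along a smooth curve is admissible if and only if $X$ is. For balanced metrics this is the theorem of Alessandrini and Bassanelli (\cite{AB1}, \cite{AB2}). For the $\ddb$-lemma it follows from the blow-up formula (\cite{RYY}, \cite{Sz}).
\end{remark}

\begin{definition}
A {\bf $(-1,-1)$-curve} is a smooth rational curve $C$ in a threefold $X$ with normal bundle $\OO(-1)^{\oplus 2}$. The {\bf flop} $X^+$ of $X$ along $C$ is obtained by blowing up $C$ and contracting the exceptional divisor $\PP^1\times\PP^1$ along its other ruling.
\end{definition}

By Kodaira's stability theorem \cite{Ko}, a $(-1,-1)$-curve in the smooth locus of a fibre of a family deforms to a $(-1,-1)$-curve in every nearby fibre.

\begin{proposition}\label{flop}
Let $X$ be a simply connected admissible Calabi-Yau threefold and $C\subset X$ a $(-1,-1)$-curve. Then $X^+$ is a simply connected admissible Calabi-Yau threefold, and $\chi(X^+)=\chi(X)$. Under the identification $H_2(X)=H_2(X\setminus C)=H_2(X^+)$, the Wall invariants of $X^+$ are those of $X$ minus $w([C])$.
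\end{proposition}

\begin{proof}
The flop replaces one curve by another, so it preserves $\pi_1$, $\chi$ and the triviality of the canonical bundle. It preserves admissibility by Remark \ref{blow}. For $x\in H^2(X)$, the flop changes $x^3$ by $-(x\cdot C)^3$ and $c_2\cdot x$ by $2(x\cdot C)$; see \cite{Fr3}. It remains to note that $p_1=-2c_2$.
\end{proof}

\subsection{Two smoothing theorems}

\begin{definition}
A {\bf semistable degeneration} is a proper holomorphic map $\pi:\XX\to\Delta$ from a connected complex manifold to a disc, which is a submersion over $\Delta\setminus\{0\}$ and whose central fibre $X_0$ is a reduced simple normal crossing divisor. We write $X_t=\pi^{-1}(t)$, and we shrink $\Delta$ whenever necessary.
\end{definition}

The first theorem is a special case of \cite[Theorem 4.2]{KN}. The union $X_0$ need not be projective; see \cite{HS}, where the theorem is used in this form.

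\begin{theorem}[Kawamata--Namikawa]\label{KN}
Let $Y$ and $Z$ be smooth projective rational threefolds, each containing a K3 surface $S$ as an anticanonical divisor. Assume that $N_{S/Y}\otimes N_{S/Z}$ is trivial. Then $X_0=Y\cup_S Z$ is the central fibre of a semistable degeneration whose other fibres are Calabi-Yau threefolds.
\end{theorem}

Here $X_t$ is diffeomorphic to the union of the complements of tubular neighbourhoods of $S$ in $Y$ and $Z$, glued along the normal circle bundle \cite{Cl1}.

The second theorem combines Friedman's criterion for first order smoothings \cite{Fr2} with the unobstructedness theorem of Tian, Kawamata and Ran (\cite{Ti}, \cite{Ka}, \cite{Ra}). For the formulation in terms of the $\ddb$-lemma see \cite{Ti} and \cite{Fr4}. The topological statement is in \cite{Cl2}.

\begin{theorem}[conifold transitions]\label{conifold}
Let $X$ be a Calabi-Yau threefold which satisfies the $\ddb$-lemma and has $b_1=h^{2,0}=0$. Let $C_1,\dots,C_r$ be disjoint $(-1,-1)$-curves such that $\sum\lambda_i[C_i]=0$ in $H_2(X,\R)$, with all $\lambda_i\ne0$. Let $\overline X$ be the nodal threefold obtained by contracting them. Then $\overline X$ has a one-parameter smoothing which is given near each node by $xy-zw=t$. The smooth fibres are Calabi-Yau threefolds, diffeomorphic to the result of surgery on $X$ along the spheres $C_i$.
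\end{theorem}

\section{Balanced metrics and the $\ddb$-lemma on smoothings}\label{sec-smooth}

This section is devoted to the following criterion, which covers both of the smoothings above.

\begin{theorem}\label{crit}
Let $\pi:\XX\to\Delta$ be a semistable degeneration of threefolds with $X_0=Y\cup Z_1\cup\dots\cup Z_r$. Assume that
\begin{description}
\item[(i)] $Y$ is admissible;
\item[(ii)] the $Z_i$ are pairwise disjoint, K\"ahler and admissible;
\item[(iii)] each $D_i=Y\cap Z_i$ is a connected surface with $b_1(D_i)=0$.
\end{description}
Then $X_t$ is admissible for all sufficiently small $t\neq 0$.
\end{theorem}

We prove it in Subsections \ref{sub-ddb}--\ref{sub-bal}, writing $Z=\bigsqcup Z_i$ and $D=\bigsqcup D_i$. First we record the consequence that we need.

\begin{corollary}\label{adm}
The smooth fibres in Theorem \ref{KN} are admissible for small $t$. The same holds in Theorem \ref{conifold} if $X$ is admissible.
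\end{corollary}

\begin{proof}
The first case is immediate. In the second case, make the base change $t=s^2$ and blow up the singular points of the total space. This gives a semistable degeneration in which $Y$ is the blow-up of $X$ along the curves $C_i$, each $Z_i$ is a smooth quadric threefold, and $D_i\cong\PP^1\times\PP^1$. By Remark \ref{blow}, $Y$ is admissible.
\end{proof}

\subsection{The $\ddb$-lemma}\label{sub-ddb}

The argument in this subsection is modelled on \cite{Fr4}, \cite{Li} and \cite{Ch}. We use Steenbrink's limit mixed Hodge structure (\cite{Ste}, \cite[Chapter 11]{PS}). Its construction requires only that the strata of $X_0$ satisfy the $\ddb$-lemma \cite{Fr4}. It gives the following facts.

The Fr\"olicher spectral sequence of $X_t$ degenerates at $E_1$ for small $t\ne0$. Let $N$ be the logarithm of the monodromy, and $z=\log t/2\pi\ii$. The Hodge filtration of $H^k(X_t,\C)$ is $e^{zN}F(t)$, where the flag $F(t)$ is holomorphic on the whole disc and $F(0)$ is the limit Hodge filtration. The weights of the limit mixed Hodge structure on $H^k$ are $k-1$, $k$ and $k+1$, with
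\begin{align*}
\Gr_{k-1}&=\operatorname{coker}\big(H^{k-1}(Y\sqcup Z)\to H^{k-1}(D)\big),\\
\Gr_{k+1}&=\ker\big(H^{k-1}(D)(-1)\to H^{k+1}(Y\sqcup Z)\big).
\end{align*}
The maps here are the restriction and Gysin maps. The piece $\Gr_k$ is a subquotient of $H^k(Y\sqcup Z)$. Up to sign, $N:\Gr_{k+1}\to\Gr_{k-1}$ is induced by the identity of $H^{k-1}(D)$.

By \cite[(5.21)]{DGMS}, the $\ddb$-lemma will follow if the Hodge filtration defines a pure Hodge structure of weight $k$ on each $H^k(X_t)$.

For $k=1$ all three graded pieces vanish. Indeed, $H^0(Z)\to H^0(D)$ is onto, $b_1(Y\sqcup Z)=0$, and $[D_i]\neq0$ in the K\"ahler manifold $Z_i$. Hence $b_1(X_t)=b_5(X_t)=0$. For $k=2$ and $k=4$ only $\Gr_k$ is non-zero, because $D$ has no odd cohomology. This piece has type $(1,1)$ or $(2,2)$, respectively. So the Hodge filtration on $H^k(X_t)$ has a single jump in the middle, and $h^{2,0}(X_t)=0$.

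Let $k=3$, and let $\Lambda\subset H^{1,1}(D,\R)$ be the image of $H^2(Y\sqcup Z,\R)$. For each $i$, the space $\Lambda$ contains a class which is K\"ahler on $D_i$ and zero on the other components. By the Hodge index theorem the intersection form is non-degenerate on $\Lambda$. The Gysin map is adjoint to the restriction, so $\Gr_4=\Lambda^\perp(-1)$, while $\Gr_2=H^2(D)/\Lambda$. Thus $N$ identifies $\Gr_4$ with $A(-1)$, where $A=\Gr_2$.

Choose a real splitting of the weight filtration, and let $G^\bullet$ be the direct sum of the Hodge filtrations of the graded pieces. We claim that
\begin{equation}\label{opp}
e^{\ii N}G^p\oplus \overline{e^{\ii N}G^{4-p}}=H^3\otimes\C\qquad\text{for all } p.
\end{equation}
This is clear on $\Gr_3$. Suppose that $(v,v')\in A(-1)\oplus A$ lies in both summands. Then $v\in A^{p-1,3-p}$ and $2\ii v\in F^pA+\overline{F^{4-p}A}$, which gives $v=0$. Then $v'\in F^pA\cap\overline{F^{4-p}A}=0$. The two summands have complementary dimensions, so \eqref{opp} follows.

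Put $y=\operatorname{Im}z=-\log|t|/2\pi$. Let $g_y$ be the real operator acting by $y^{-1}$, $y^{-1/2}$ and $1$ on the summands of weights 2, 3 and 4. Then $g_ye^{\ii yN}=e^{\ii N}g_y$, and $g_yF(0)\to G$ as $y\to\infty$. Since $F(t)=(1+O(|t|))F(0)$ and $y|t|\to0$, we also have $g_yF(t)\to G$. Therefore the image of $e^{zN}F(t)$ under the real operator $g_ye^{-(\operatorname{Re}z)N}$ converges to $e^{\ii N}G$ as $t\to0$. Condition \eqref{opp} is open, so $H^3(X_t)$ carries a pure Hodge structure for small $t\neq 0$.

\subsection{Closed $(2,2)$-forms on the total space}

\begin{lemma}\label{22}
After shrinking $\Delta$, every class in $H^4(\XX,\R)$ is represented by a closed real $(2,2)$-form.
\end{lemma}

\begin{proof}
The sequence
\[
\Omega^1_{X_0}\to\Omega^1_Y\oplus\Omega^1_Z\to\Omega^1_D\to0
\]
is exact, and the kernel of its first map is supported on $D$; see \cite{Fr1}. By Serre duality, $H^3(Y,\Omega^1)$, $H^3(Z,\Omega^1)$ and $H^2(D,\Omega^1)$ vanish. Hence $H^3(X_0,\Omega^1_{X_0})=0$.

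The fibres of $\pi$ have dimension 3, so $R^3\pi_*$ is right exact on coherent sheaves. By Nakayama's lemma, $R^3\pi_*\Omega^1_{\XX/\Delta}=0$ near the origin. The exact sequence $0\to\OO_\XX\,dt\to\Omega^1_\XX\to\Omega^1_{\XX/\Delta}\to0$ now shows that
\[
H^3(\XX,\Omega^1_\XX)=dt\wedge H^3(\XX,\OO).
\]
Choose finitely many generators $\xi_i$ of the $\OO(\Delta)$-module $H^3(\XX,\OO)$, and write $\partial \xi_i=\sum_j a_{ij}(t)\,dt\wedge \xi_j$. Then
\[
\partial\Big(\sum_i f_i\xi_i\Big)=\sum_j\Big(f_j'+\sum_i f_ia_{ij}\Big)dt\wedge \xi_j.
\]
An inhomogeneous linear system of holomorphic differential equations on a disc always has a solution. Therefore $\partial:H^3(\XX,\OO)\to H^3(\XX,\Omega^1_\XX)$ is onto.

Let $u$ be a closed real 4-form. Since $H^4(\XX,\OO)=0$, we may subtract a real exact form and assume that $u^{0,4}=u^{4,0}=0$. Then $u^{1,3}$ is $\overline\partial$-closed. So $u^{1,3}=\partial \xi+\overline\partial v$, where $\xi$ is a $\overline\partial$-closed $(0,3)$-form and $v$ is a $(1,2)$-form. The form $u-d(\xi+v+\overline \xi+\overline v)$ has type $(2,2)$.
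\end{proof}

\subsection{Balanced metrics}\label{sub-bal}

We need two results on positive currents. The first is Michelsohn's criterion \cite{Mi}. A compact complex threefold without a balanced metric carries a non-zero positive current of bidimension $(2,2)$ which vanishes on all closed $(2,2)$-forms. Such a current is $dd^c$-closed.

The second is an extension theorem (\cite{DEE}, \cite[Theorem 1.3]{DS}). Let $T$ be a positive $dd^c$-closed current on the complement of an analytic set, with locally finite mass near that set. Then its extension by zero $\widetilde T$ satisfies $dd^c\widetilde T\leq0$.

Let $\Phi_Y$ be the square of a balanced form on $Y$, and $\Phi_Z$ the square of a K\"ahler form on $Z$. After rescaling on each $Z_i$, we may assume that $\int_{D_i}\Phi_Y=\int_{D_i}\Phi_Z$ for all $i$. By the Mayer-Vietoris sequence, the classes of $\Phi_Y$ and $\Phi_Z$ are the restrictions of a class in $H^4(X_0,\R)=H^4(\XX,\R)$. Represent it by a closed real $(2,2)$-form $\Psi$, using Lemma \ref{22}. By the $\ddb$-lemma, $\Psi|_Y-\Phi_Y$ and $\Psi|_Z-\Phi_Z$ are $dd^c$-exact.

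Suppose that $X_{t_j}$ is not balanced for a sequence $t_j\to0$, $t_j\neq 0$. Let $T_j$ be the currents given by Michelsohn's criterion. Regard them as currents on $\XX$, and normalize them to have mass 1 with respect to a fixed Hermitian metric. A subsequence converges to a strongly positive current $T$ of mass 1, supported on $X_0$, such that
\begin{equation}\label{limit}
dd^cT=0,\qquad T\wedge dt=0,\qquad \langle T,\Psi\rangle=0.
\end{equation}
Write $T=T_Y+T_Z+T_D$, where the summands are the restrictions of $T$ to $Y\setminus D$, $Z\setminus D$ and $D$. Away from $D$, the form $dt$ generates the conormal bundle of $X_0$. Hence $T_Y$ and $T_Z$ are direct images of positive currents on $Y$ and $Z$. They are $dd^c$-closed outside $D$, so the extension theorem gives
\begin{equation}\label{signs}
dd^cT_Y\leq0,\qquad dd^cT_Z\leq0,\qquad dd^cT_D=-dd^cT_Y-dd^cT_Z\geq0.
\end{equation}

In particular, $dd^cT_D$ has measure coefficients and is supported on $D$. Let $s$ be a local holomorphic function vanishing on $D$, and let $\psi$ be a test $(1,1)$-form. Then
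\[
0=\langle \ii\ddb\, T_D,|s|^2\psi\rangle=\langle T_D,\ii ds\wedge d\overline s\wedge\psi\rangle.
\]
Since $T_D$ is strongly positive, it follows that $T_D$ is tangent to $D$. That is, $T_D=h[D]$ for a non-negative distribution $h$ on $D$. By \eqref{signs}, $h$ is plurisubharmonic, so it equals a constant $h_i\geq0$ on each compact surface $D_i$. Thus $dd^cT_D=0$, and \eqref{signs} gives $dd^cT_Y=dd^cT_Z=0$. We conclude that
\[
\langle T,\Psi\rangle=\langle T_Y,\Phi_Y\rangle+\langle T_Z,\Phi_Z\rangle+\sum_i h_i\int_{D_i}\Phi_Y>0.
\]
This contradicts \eqref{limit} and completes the proof of Theorem \ref{crit}. \qed

\section{Threefolds with prescribed rational curves}\label{sec-curves}

Fix an integer $b\geq0$ and put $n=4b$. Let $F$ be a free abelian group with basis $f_1,\dots,f_b$, and let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\Z^n$. Define $\kappa:\Z^n\to F$ by
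\begin{equation}\label{kappa}
\kappa(\varepsilon_{4\alpha-3})=\kappa(\varepsilon_{4\alpha})=f_\alpha,\qquad
\kappa(\varepsilon_{4\alpha-2})=\kappa(\varepsilon_{4\alpha-1})=-f_\alpha .
\end{equation}
The pattern of signs $(+,-,-,+)$ is chosen to make the Wall invariants cancel. Note that $\kappa$ maps the set of vectors with non-negative entries onto $F$. Its kernel contains $(1,\dots,1)$ and is generated by the $3b$ vectors
\begin{equation}\label{rel}
\varepsilon_{4\alpha-3}+\varepsilon_{4\alpha-2},\qquad
\varepsilon_{4\alpha-2}+\varepsilon_{4\alpha},\qquad
\varepsilon_{4\alpha-1}+\varepsilon_{4\alpha}.
\end{equation}

The rest of this section proves the following theorem.

\begin{theorem}\label{curves}
Let $v_1,\dots,v_r\in\Z^n$, $r\geq1$, be vectors with non-negative entries, not necessarily distinct or non-zero. There are an integer $m\geq1$ and a set $\mathcal G\subset\Z$, meeting every interval of 64 consecutive sufficiently large integers, with the following property. For each $g\in\mathcal G$ there is a simply connected admissible Calabi-Yau threefold $X$ such that
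\begin{description}
\item[(i)] $H_2(X)=\Z^n/\langle(m,\dots,m)\rangle$;
\item[(ii)] $X$ contains pairwise disjoint $(-1,-1)$-curves of classes $v_1,\dots,v_r$;
\item[(iii)] the Wall invariants of $X$ vanish on $\kappa^*F^*\subset H^2(X)$;
\item[(iv)] $\chi(X)=-38-4nm^2-2g$.
\end{description}
\end{theorem}

Choose integers $d_\nu\geq1$ such that $4d_\nu$ is at least the sum of the entries of $v_\nu$, and put
\[
m=8(d_1+\dots+d_r).
\]
This number is fixed before the K3 surface is chosen.

\subsection{A K3 surface with two quartic models}

Let $a$ and $c$ be integers with
\begin{equation}\label{ac}
a\geq(n+1)m,\qquad a^2\leq c\leq 2a^2-2.
\end{equation}
Consider the lattice with basis $L,L_1,L_2$ and Gram matrix
\[
4\begin{pmatrix}1&a&a\\ a&1&c\\ a&c&1\end{pmatrix}.
\]
The vectors $L_1-aL$ and $L_2-aL$ are orthogonal to $L$. They span a negative definite plane, because $|c-a^2|<a^2-1$. So the lattice is even, of signature $(1,2)$. By \cite[Corollary 2.9]{Mo}, it is the Picard lattice of a projective K3 surface $S$.

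All intersection numbers in this lattice are divisible by 4. In particular there are no $(-2)$-classes, and the ample cone is the positive cone. Changing the signs of all three generators if necessary, we assume that $L$ is ample. By Saint-Donat's theorem \cite{SD}, an ample class of square at least 4 is very ample, unless it has degree 1 or 2 on an elliptic curve or is twice a class of square 2. These exceptions cannot occur on $S$, so every ample class is very ample. In particular, $L_1$ and $L_2$ give two embeddings of $S$ as a quartic in $\PP^3$.

Put
\[
B=4L_1+4L_2-nmL.
\]
Writing $m'=(n+1)m$, we get from \eqref{ac}
\[
(B-mL)\cdot L=32a-4m'>0,\qquad (B-mL)^2=128+128c-64am'+4m'^2>0.
\]
Thus $B-mL$ is very ample. A smooth curve in $|B|$ has genus
\[
g=\tfrac12B^2+1=64c+65-32anm+2n^2m^2.
\]
Let $\mathcal G$ be the set of these numbers, for all $(a,c)$ satisfying \eqref{ac}. For fixed $a$ they form an arithmetic progression with difference 64, running from $64a^2+O(a)$ to $128a^2+O(a)$. The ranges for $a$ and $a+1$ overlap when $a$ is large. Hence $\mathcal G$ meets every interval of 64 consecutive sufficiently large integers.

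\subsection{The rational curves and the blow-ups}

Embed $S$ into $\PP^3$ by $L_1$. Choose smooth rational curves $C_1,\dots,C_r\subset\PP^3$ of degrees $d_1,\dots,d_r$. After moving them by general projective transformations, they are pairwise disjoint and transverse to $S$. We call the $m/2$ points of $S\cap\bigcup C_\nu$ the {\bf marked points}. At a marked point $x\in C_\nu$, the plane $T_xS$ is identified with the fibre of the normal bundle $N_{C_\nu}$.

\begin{lemma}\label{lines}
One can choose a line $\tau_x\subset T_xS$ at each marked point so that, for every $\nu$, the sheaf of sections of $N_{C_\nu}$ with values in $\tau_x$ at all $x\in C_\nu\cap S$ is isomorphic to $\OO(-1)^{\oplus2}$.
\end{lemma}

\begin{proof}
The bundle $N_{C_\nu}$ is globally generated of degree $4d_\nu-2$, so it has $4d_\nu$ independent sections. We impose the $4d_\nu$ conditions one at a time. A vector bundle on $\PP^1$ with a non-zero section has a summand of non-negative degree. Hence it has a section which does not vanish at the next point $x$. If $\tau_x$ does not contain the value of this section, then $h^0$ drops by one. At the end we have a bundle of rank 2 and degree $-2$ without sections, which must be $\OO(-1)^{\oplus2}$.
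\end{proof}

Label the marked points by the numbers $0,1,\dots,n$ as follows. For $j\geq1$, the number of points of $C_\nu\cap S$ with label $j$ is the $j$-th entry of $v_\nu$. All remaining points get the label 0.

\begin{lemma}
There are distinct smooth connected curves $\Gamma_1,\dots,\Gamma_n\in|mL|$ and $\Gamma_0\in|B|$ such that the marked points on $\Gamma_j$ are exactly those with label $j$, and $T_x\Gamma_j=\tau_x$ at each of them.
\end{lemma}

\begin{proof}
The points with label $j$, together with their lines $\tau_x$, form a subscheme of $S$ of length at most $m$. Let $\mathcal I_j$ be its ideal sheaf. Since $L$ is very ample, $\mathcal I_j(mL)$ is globally generated. So is $\mathcal I_0(B)$, because $B-mL$ is very ample.

Consider the zero curve of a general section. It avoids the other marked points, and it is smooth away from the subscheme by Bertini's theorem. At a point $x$ of the subscheme, $\mathcal I_j$ has the form $(s_1,s_2^2)$ in suitable coordinates. So the curve is smooth at $x$ as well, with tangent line $\tau_x$. It is connected because it is ample.
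\end{proof}

Blow up $\PP^3$ along $\Gamma_1$. The strict transform of $S$ is isomorphic to $S$, and we identify the two. Next blow up $\Gamma_2\subset S$, and continue with $\Gamma_3,\dots,\Gamma_n$ and finally $\Gamma_0$. The result is a smooth projective rational threefold $Y$. It contains $S$ as an anticanonical divisor with normal bundle
\[
N_{S/Y}=4L_1-nmL-B=-4L_2 .
\]

Near a marked point, choose coordinates with $S=\{x=0\}$, $C_\nu=\{y=z=0\}$ and $\Gamma_j=\{x=z=0\}$. In the chart $z=xz'$ of the blow-up, the strict transform of $C_\nu$ is $\{y=z'=0\}$, and it does not meet $S$. Its normal bundle is generated by $\partial_y$ and $\partial_{z'}=x\partial_z$. By Lemma \ref{lines}, the strict transforms of the $C_\nu$ are therefore disjoint $(-1,-1)$-curves in $Y\setminus S$.

Let $Z=\PP^3$, with $S$ embedded by $L_2$. Then $N_{S/Z}=4L_2$, so Theorem \ref{KN} applies to $Y\cup_SZ$. Let $X$ be a smooth fibre close to the central one. It is an admissible Calabi-Yau threefold by Corollary \ref{adm}. The curves $C_\nu$ deform to disjoint $(-1,-1)$-curves in $X$.

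\subsection{The topology of the smoothing}

Write $X=U_Y\cup_PU_Z$. Here $U_Y$ and $U_Z$ are the complements of tubular neighbourhoods of $S$, and $P\to S$ is a circle bundle with Euler class $\pm4L_2$. Let $l\in H_2(Y)$ be the class of a general line. Let $E_j\in H^2(Y)$ be the total transform of the exceptional divisor over $\Gamma_j$, and $e_j\in H_2(Y)$ the class of its general fibre. Then $l,e_0,\dots,e_n$ is a basis of $H_2(Y)$, and
\[
E_i\cdot e_j=-\delta_{ij},\qquad E_i\cdot l=0,\qquad S\cdot e_j=1,\qquad S\cdot l=4,\qquad E_j|_S=\Gamma_j .
\]

\medskip\noindent{\bf The fundamental group.}
The groups $\pi_1(U_Y)$ and $\pi_1(U_Z)$ are normally generated by a meridian of $S$. In $U_Y$ the meridian bounds a disc, since the sphere $e_0$ meets $S$ transversally in one point. By van Kampen's theorem, $X$ is simply connected.

\medskip\noindent{\bf Proof of (i) and (ii).}
Since $H_1(S)=0$, the exact sequences of the pairs $(Y,U_Y)$ and $(Z,U_Z)$ give
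\[
H_2(U_Y)=\{\gamma\in H_2(Y)\mid\gamma\cdot S=0\},\qquad H_2(U_Z)=0,\qquad H_1(U_Z)=\Z/4.
\]
A basis of $H_2(U_Y)$ is formed by $l-4e_0$ and the classes $\varepsilon_j:=e_0-e_j$, $1\leq j\leq n$.

By the Gysin sequence, $H_2(P)=\{\sigma\in H_2(S)\mid\sigma\cdot L_2=0\}$, and $H_1(P)=\Z/4$ is generated by the meridian. Thus $H_1(P)\to H_1(U_Z)$ is an isomorphism. The Mayer-Vietoris sequence now shows that $H_2(X)$ is the cokernel of $H_2(P)\to H_2(U_Y)$. This map is
\[
\sigma\mapsto(\sigma\cdot L_1)\,l-\sum_{j=0}^n(\sigma\cdot\Gamma_j)\,e_j
=(\sigma\cdot L_1)(l-4e_0)+m(\sigma\cdot L)\sum_{j=1}^n\varepsilon_j .
\]
The classes $L,L_1,L_2$ form a basis of a primitive sublattice of the unimodular lattice $H^2(S)$. So the pair $(\sigma\cdot L_1,\sigma\cdot L)$ takes all values in $\Z^2$ as $\sigma$ runs through $H_2(P)$. This proves (i).

If $C_\nu$ carries $n_j$ marked points with label $j$, then $\sum_{j=0}^n n_j=4d_\nu$, and its strict transform has class
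\[
d_\nu l-\sum_{j=0}^n n_je_j=d_\nu(l-4e_0)+\sum_{j=1}^n n_j\varepsilon_j .
\]
This equals $v_\nu$ in $H_2(X)$, which proves (ii).

\medskip\noindent{\bf Proof of (iii).}
Let $x\in F^*$, put $x_j=x(\kappa\varepsilon_j)$, and consider
\[
E=\sum_{j=1}^n x_jE_j\in H^2(Y).
\]
Since $\sum x_j=0$, we have $E|_S=0$. So $E$ comes from a class with compact support in the interior of $U_Y$. Its extension by zero to $X$ takes the value $x_j$ on $\varepsilon_j$, and is therefore $\kappa^*x$. Hence it suffices to show that $E^3=0$ and $p_1(Y)\cdot E=0$. Moreover $p_1=c_1^2-2c_2$, and $c_1(Y)^2\cdot E=S^2\cdot E=0$. So the second equality is equivalent to $c_2(Y)\cdot E=0$.

Consider the blow-up of a threefold along a smooth curve $\Gamma$, with exceptional divisor $E_\Gamma$. For a class $\eta$ pulled back from the base and an integer $\lambda$, one has (\cite[Chapter 4, \S6]{GH})
\begin{align*}
(\eta+\lambda E_\Gamma)^3&=\eta^3-3\lambda^2(\eta\cdot\Gamma)-\lambda^3\deg N_\Gamma,\\
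c_2\cdot(\eta+\lambda E_\Gamma)&=c_2\cdot\eta+\eta\cdot\Gamma+\lambda\,(c_1\cdot\Gamma),
\end{align*}
where the right hand sides are computed on the base.

Put $q=(mL)^2$, $q_1=4L_1\cdot mL$ and $s_j=x_1+\dots+x_j$. At the $j$-th blow-up, $1\leq j\leq n$, we have $\eta=\sum_{i<j}x_iE_i$, $\lambda=x_j$, and
\[
\eta\cdot\Gamma_j=qs_{j-1},\qquad c_1\cdot\Gamma_j=q_1-(j-1)q,\qquad \deg N_{\Gamma_j}=q_1-(j-2)q .
\]
The last blow-up contributes nothing, because $E\cdot\Gamma_0=0$ and the coefficient of $E_0$ is zero. Therefore
\begin{align*}
E^3&=-\sum_{j=1}^n\Big(3q\,s_{j-1}x_j^2+\big(q_1-(j-2)q\big)x_j^3\Big),\\
c_2(Y)\cdot E&=\sum_{j=1}^n\Big(q\,s_{j-1}+\big(q_1-(j-1)q\big)x_j\Big).
\end{align*}
By \eqref{kappa}, on each block $j=4\alpha-3,\dots,4\alpha$ the numbers $x_j$ are $(y,-y,-y,y)$, where $y=x(f_\alpha)$. The numbers $s_{j-1}$ are then $(0,y,0,-y)$. Hence the sums of $s_{j-1}$, $s_{j-1}x_j^2$, $x_j$, $jx_j$, $x_j^3$ and $jx_j^3$ over a block all vanish. So both expressions are zero. By polarization the trilinear form vanishes on $\kappa^*F^*$, which proves (iii).

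\medskip\noindent{\bf Proof of (iv).}
We have $\chi(\Gamma_j)=-4m^2$ for $j\geq1$, so $\chi(Y)=4-4nm^2+2-2g$. Thus
\[
\chi(X)=\chi(Y)+\chi(Z)-2\chi(S)=-38-4nm^2-2g .
\]
This completes the proof of Theorem \ref{curves}. \qed

\section{Calabi-Yau structures on spin 6-manifolds}\label{sec-main}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $M$ be a closed, oriented, simply connected smooth 6-manifold with $w_2(M)=0$. There is an integer $k_0$ such that, for every $k\geq k_0$, the manifold $M\#k(S^3\times S^3)$ admits a complex structure, compatible with the orientation, with the following properties.
\begin{description}
\item[(i)] The canonical bundle is holomorphically trivial.
\item[(ii)] There is a balanced metric.
\item[(iii)] The $\ddb$-lemma holds, and $h^{1,0}=h^{2,0}=0$.
\item[(iv)] There is no pluriclosed metric. In particular, the complex structure is non-K\"ahler.
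\end{description}
\end{theorem}

\begin{proof}
By Lemma \ref{free}, we have $M=M'(\gamma_1,\dots,\gamma_s)$, where $F=H_2(M')$ is free, of rank $b$ say. By Theorem \ref{wall} (i) and Lemma \ref{gen}, the Wall invariants of $M'$ are $-w(\ell_1)-\dots-w(\ell_u)$ for some $\ell_i\in F$. Lift each $\ell_i$ and each $\gamma_i$ through $\kappa$ to a vector in $\Z^{4b}$ with non-negative entries. We apply Theorem \ref{curves} to the following list of vectors:
\begin{description}
\item[(A)] the lifts of $\ell_1,\dots,\ell_u$;
\item[(B)] two copies of each of the $3b$ vectors \eqref{rel};
\item[(C)] two copies of the lift of each of $\gamma_1,\dots,\gamma_s$;
\item[(D)] 64 copies of the zero vector.
\end{description}
The list depends only on $M$, and so do the resulting $m$ and $\mathcal G$. Let $g\in\mathcal G$ be large, let $X$ be the corresponding threefold, and let $0\leq j\leq63$.

\medskip\noindent{\bf The complex structure.}
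Let $X^+$ be obtained from $X$ by flopping the curves of type (A). By Proposition \ref{flop}, it is a simply connected admissible Calabi-Yau threefold. It contains the curves of types (B), (C) and (D), with the same homology classes as before.

Consider all the curves of types (B) and (C), together with $j$ curves of type (D). Give the two curves in each pair the coefficients $1$ and $-1$, and give the curves of type (D) the coefficient 1. This is a relation in $H_2(X^+)$ in which no coefficient is zero. By Theorem \ref{conifold} and Corollary \ref{adm}, contracting these curves and smoothing the nodes gives an admissible Calabi-Yau threefold $X_{g,j}$. If the collection of curves is empty, we put $X_{g,j}=X^+$. Thus (i), (ii) and (iii) hold for $X_{g,j}$.

At least one curve of type (D) has not been contracted. It deforms to a rational curve $C\subset X_{g,j}$ which is homologous to zero. By the $\ddb$-lemma, the current of integration over $C$ is $dd^c$-exact. A pluriclosed Hermitian form would therefore have zero integral over $C$, which is impossible. This proves (iv).

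\medskip\noindent{\bf The diffeomorphism type.}
The manifold $X_{g,j}$ is obtained from $X^+$ by surgery along the contracted curves. We perform these surgeries in three stages.

First, take one curve from each pair of type (B), and call the result $W$. The vectors \eqref{rel} generate $\ker\kappa$, which contains $(m,\dots,m)$. So $\kappa$ identifies $H_2(W)$ with $F$. By Theorem \ref{curves} (iii), Proposition \ref{flop} and Remark \ref{surg} (ii), the Wall invariants of $W$ are $-w(\ell_1)-\dots-w(\ell_u)$. These are the Wall invariants of $M'$. Moreover,
\[
b_3(W)=2+2b-\chi(W)=2+8b-\chi(X).
\]
By Theorem \ref{curves} (iv), we get $b_3(W)-b_3(M')=2(g+k_1)$, where the integer $k_1$ does not depend on $g$. For large $g$, Theorem \ref{wall} (ii) gives a diffeomorphism
\[
W\cong M'\#(g+k_1)(S^3\times S^3)
\]
which induces the identity on $F$.

Second, take one curve from each pair of type (C). These spheres represent $\gamma_1,\dots,\gamma_s$ in $H_2(W)$. Since the surgery depends only on the homology classes, the result is $M\#(g+k_1)(S^3\times S^3)$.

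Third, the remaining $3b+s+j$ spheres are now homologous to zero. By Remark \ref{surg} (iii), each of them adds one copy of $S^3\times S^3$. Hence\[
X_{g,j}\cong M\#(g+j+k_1+3b+s)(S^3\times S^3).
\]
Every sufficiently large integer has the form $g+j$ with $g\in\mathcal G$ and $0\leq j\leq63$. This proves the theorem.
\end{proof}

\begin{corollary}\label{iff}
For a closed, oriented, simply connected smooth 6-manifold $M$, the following are equivalent.
\begin{description}
\item[(i)] $w_2(M)=0$.
\item[(ii)] For some $k$, the manifold $M\#k(S^3\times S^3)$ underlies a Calabi-Yau threefold.
\item[(iii)] For all large $k$, the manifold $M\#k(S^3\times S^3)$ underlies a balanced Calabi-Yau threefold satisfying the $\ddb$-lemma.
\end{description}
\end{corollary}

\begin{proof}
Theorem \ref{main} shows that (i) implies (iii), and (iii) clearly implies (ii). Finally, (ii) implies (i), because $w_2$ is the reduction of $c_1$ and is unchanged by connected sum with $S^3\times S^3$.
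\end{proof}

\section{Examples}\label{sec-ex}

\begin{example}
For $M=S^6$ we recover, for large $k$, the complex structures with trivial canonical bundle on $\#k(S^3\times S^3)$ of \cite{Fr3} and \cite{LT}, with balanced metrics as in \cite{FLY}. The theorem applies equally to $\C\PP^3$, to connected sums of copies of $\C\PP^3$ and $S^2\times S^4$, and to the smooth manifold underlying any simply connected projective threefold whose canonical class is divisible by 2.
\end{example}

\begin{example}
Taking $M=\#b(S^2\times S^4)$, we obtain for every $b\geq0$ and every sufficiently large $h$ a simply connected balanced Calabi-Yau threefold with Hodge numbers
\[
h^{1,1}=b,\qquad h^{2,1}=h .
\]
It satisfies the $\ddb$-lemma, and its cubic form and second Chern class both vanish.
\end{example}

\begin{corollary}
\leavevmode
\begin{description}
\item[(i)] Every finitely generated abelian group is the second homology group of a simply connected balanced Calabi-Yau threefold satisfying the $\ddb$-lemma.
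\item[(ii)] A symmetric trilinear form $\mu$ and a linear form $c_2$ on $\Z^b$ are the cup form and the second Chern class of such a threefold with torsion-free homology if and only if
\[
\mu(x,x,y)\equiv\mu(x,y,y)\pmod 2,\qquad 2\mu(x,x,x)+c_2(x)\equiv0\pmod{12}
\]
for all $x,y\in\Z^b$.
\end{description}
\end{corollary}

\begin{proof}
By Remark \ref{surg} (i), every finitely generated abelian group is the second homology of a spin 6-manifold obtained by surgery on some $\#b(S^2\times S^4)$. This gives (i). The conditions in (ii) are \eqref{cong} with $p=-2c_2$, so (ii) follows from Theorems \ref{wall} and \ref{main}.
\end{proof}

\begin{remark}
On a K\"ahler Calabi-Yau threefold the cubic form satisfies the Hodge index theorem, and $c_2$ is non-negative on the K\"ahler cone. The corollary shows that a balanced metric, a holomorphic volume form and the Hodge decomposition together impose no constraint of this kind.
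\end{remark}

\begin{remark}
Our construction gives a very large $k_0$, and it says nothing about $M$ itself. For instance, $S^6$ and $\C\PP^3$ have $b_3=0$, so they carry no Calabi-Yau structure. It would be interesting to find the minimal value of $k_0$. It would also be interesting to know whether Theorem \ref{main} extends to non-trivial fundamental groups, starting with the group $\Z^2$ of the suspensions in \cite{QW} and \cite{FGV}.
\end{remark}

\end{document}
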